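\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sa}{\langle\,\rangle}
\newcommand{\wh}{{\circ}}
\newcommand{\bl}{{\bullet}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Arc diagrams and equivariant $K$-theory]{Arc diagrams and a shifted Littlewood--Richardson rule in equivariant $K$-theory}
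\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05E05, 05E14, 14M15, 14N15, 19L47}
\keywords{Lagrangian Grassmannian, orthogonal Grassmannian, equivariant $K$-theory, transition formula}

\begin{abstract}
We give a combinatorial rule for all Schubert structure constants in the torus-equivariant $K$-theory of the Lagrangian and maximal orthogonal Grassmannians. The rule is a sum over sequences of moves on arc diagrams, and each summand is positive in the sense of Anderson, Griffeth, and Miller. It specializes to a Graham-positive rule for the equivariant cohomology of both spaces and to a counting rule for the ordinary $K$-theory of the Lagrangian Grassmannian. Finding such rules was posed as a problem by Estupi\~n\'an-Salamanca and Pechenik (2025), among others. The proof is algebraic and rests on a transition formula for involutions whose fixed points come in two colors.
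\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Schubert varieties of a Grassmannian give a basis of its cohomology, of its $K$-theory, and of the torus-equivariant versions of these rings. In all four rings, the structure constants are computed by positive combinatorial rules. These are the classical Littlewood--Richardson rule and the rules of A.~Buch \cite{Buch}, A.~Knutson and T.~Tao \cite{KT}, and O.~Pechenik and A.~Yong \cite{PY:KT}. The last concerns equivariant $K$-theory, from which the other three theories are obtained by specialization.

Less is known for the \emph{maximal isotropic Grassmannians} $\OG(n,2n+1)$ and $\LG(n,2n)$. Up to powers of $2$, their cohomological structure constants are the coefficients $b_{\lambda,\mu}^\nu$ for products of Schur $P$-functions \cite{Pragacz}, first computed by J.~Stembridge \cite{Stembridge}. S.~Estupi\~n\'an-Salamanca and Pechenik \cite[Theorem~1.1]{EP} gave a new rule for $b_{\lambda,\mu}^\nu$ by \emph{constructed tableaux}. They were motivated in part by two open problems: to find a rule for the equivariant cohomology of either space, and to find one for the $K$-theory of $\LG(n,2n)$. We solve both problems by giving a rule in equivariant $K$-theory.

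We treat two cases side by side. In \newword{type C}, let $\cX=\LG(n,2n)$ and let $\Lambda$ consist of all subsets $\lambda=\{\lambda_1>\dots>\lambda_\ell\}$ of $[n]=\{1,\dots,n\}$, viewed as strict partitions. In \newword{type D}, let $n$ be even, let $\cX$ be a component of $\OG(n,2n)$, and let $\Lambda$ consist of the subsets of even cardinality. Here $\lambda$ stands for the strict partition $(\lambda_1-1,\dots,\lambda_\ell-1)$. In both types, $\ell(\lambda)$ is the cardinality of the subset, $|\lambda|$ is the size of the partition, and $\mu\le\nu$ denotes containment of shifted shapes. The simple roots are $t_{i+1}-t_i$, together with $2t_1$ in type C and $t_1+t_2$ in type D. Put $T_i=e^{-t_i}$ and $T^\lambda=\prod_{i\in\lambda}T_i$. Type D covers every maximal orthogonal Grassmannian: the structure constants do not change when $n$ increases, and those of $\OG(n-1,2n-1)\cong\cX$ are obtained by setting $T_1=1$.

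Let $\cO^\lambda\in K_T(\cX)$ be the class of the structure sheaf of the Schubert variety of codimension $|\lambda|$ indexed by $\lambda$, and write
\[
\cO^\lambda\cdot\cO^\mu=\sum_{\nu\in\Lambda}(-1)^{|\nu|-|\lambda|-|\mu|}\,K_{\lambda,\mu}^\nu\,\cO^\nu .
\]
Then $K_{\lambda,\mu}^\nu=0$ unless $\mu\le\nu$. D.~Anderson, S.~Griffeth, and E.~Miller \cite{AGM}, extending \cite{Graham,Brion}, proved geometrically that $K_{\lambda,\mu}^\nu$ is a polynomial with nonnegative integer coefficients in the quantities $e^{-\alpha}-1$, for $\alpha$ simple. Our main result is a formula in which every term has this property.

\begin{theorem}\label{thm:main}
In type C or D, let $\lambda,\mu,\nu\in\Lambda$ with $\mu\le\nu$. Then
\[
K_{\lambda,\mu}^\nu=\sum_{\pi}\frac{T^\lambda}{T^\nu}\,\wt(\pi),
\]
where $\pi$ ranges over the paths from the diagram $z(\mu,\nu)$ to the diagram $z(\emptyset,\lambda)$. Each summand has the form $e^{-\gamma}\prod(e^{-\alpha}-1)$, where $\gamma$ is a sum of simple roots and the product has one positive root $\alpha$ for each idle move of $\pi$.
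\end{theorem}

Diagrams, paths, and idle moves are defined in Section~\ref{sec:rule}. The two problems above are answered by the following specializations.

\begin{corollary}\label{cor:main}
Consider the paths of Theorem~\ref{thm:main}.
\begin{enumerate}
\item In $K(\cX)$, the coefficient of $\cO^\nu$ in $\cO^\lambda\cdot\cO^\mu$ is $(-1)^{|\nu|-|\lambda|-|\mu|}$ times the number of paths with no idle move.
\item In $H_T^\star(\cX)$, the corresponding structure constant is the sum, over paths with exactly $|\lambda|+|\mu|-|\nu|$ idle moves, of the product of the roots $\alpha$ of the idle moves.
\end{enumerate}
In particular, in type D with $|\nu|=|\lambda|+|\mu|$, the paths with no idle move are counted by $b_{\lambda,\mu}^\nu$.
\end{corollary}

To our knowledge, the only complete positive rules previously available beyond ordinary cohomology were those for the non-equivariant $K$-theory of the orthogonal Grassmannian \cite{CTY,BS,PY:genomic}. For $K(\LG(n,2n))$, there is a Pieri rule \cite{BR} and a conjecture for the case that one factor has trapezoidal shape \cite{AHHP}; see also \cite{Marberg} for expansions of $K$-Stanley functions. Equivariantly, there are Chevalley and Pieri rules \cite{BCMP,LiRavikumar}, and a conjectural rule for a specialization of the weights \cite{RYY}, of which some cases are proved in \cite{Robichaux}. T.~Ikeda and H.~Naruse \cite{IN} single out the determination of $K_{\lambda,\mu}^\nu$ as an open question.

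Our method descends from the transition formulas of A.~Lascoux and M.-P.~Sch\"utzenberger \cite{LS,Lascoux}. Z.~Hamaker, E.~Marberg, and B.~Pawlowski \cite{HMP:transition,HMP:positivity} proved transition formulas for the involution Schubert polynomials of B.~Wyser and Yong \cite{WY}, and these already compute $b_{\lambda,\mu}^\nu$. In type D, our polynomials are the symplectic Grothendieck polynomials of \cite{WY,MP:orbits}, and Proposition~\ref{prop:transition} is a form of the transition formula of Marberg and Pawlowski \cite{MP:symplectic}. We reprove it alongside type C. There are two new ingredients. The first is a $K$-theoretic transition formula in type C, for which we color the fixed points of an involution. (The colors are suggested by local systems on orbits, as in \cite{LV}, but we use no such geometry.) The second is a specialization that turns a single diagram into the product of a Schubert class and a dual Schubert class. As in \cite{MS}, one factor is given its own alphabet of parameters during the proof.

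\subsection{Diagrams and paths}\label{sec:rule}

A \newword{diagram} $z$ is a finite row of positions, each holding an end of an arc, a white dot $\wh$, or a black dot $\bl$. Arcs may cross. In type D there are no dots. We write $z(i)$ for the other end of the arc at $i$, with $z(i)=i$ for a dot. Juxtaposition denotes concatenation, $\bar u$ is $u$ with all colors reversed, and $\langle u\rangle$ is $u$ enclosed in a new arc. We call $\sa$ a \newword{short arc}. A diagram is \newword{trivial} if it consists of white dots (type C) or of short arcs (type D).

For adjacent positions $i,i+1$, define the formal sum
\[
\theta_i z=\begin{cases}
z+z', & \text{if $z(i)>z(i+1)$ and $z(i)\neq i+1$};\\
z+z^{\wh\wh}+z^{\bl\bl}, & \text{if $z(i)=i+1$, in type C};\\
z, & \text{if $i$ and $i+1$ hold dots of different colors};\\
0, & \text{otherwise.}
\end{cases}
\]
Here $z'$ is obtained by exchanging the two entries, which we call a \newword{swap}. The diagrams $z^{\wh\wh}$ and $z^{\bl\bl}$ are obtained by replacing the short arc with two dots.

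\begin{definition}
Let $v$ be a diagram, with positions numbered from $1$. Let $(p,q)$ be an arc of $v$ such that no arc starting before $p$ ends after $q$. Slide its left end to position $1$, shifting the intervening entries right, and then apply $\theta_1,\theta_2,\dots,\theta_{p-1}$ in this order. The resulting sum $\Phi(v)$ is the \newword{sweep} of the arc. It contains $v$ exactly once, as the term where every step is a swap.

In type C, for a diagram $u$, sweep the final arc of $u\sa$. Keep the terms whose next-to-last entry is a white dot, and erase that dot. Call the result $\Phi_\wh(u)$. Define $\Phi_\bl(u)$ in the same way with a black dot.
\end{definition}

A \newword{cell} of $z$ is a pair $p\le q$ with $z(p)>q$ and $z(q)>p$, or a pair $(p,p)$ where $p$ holds a black dot. In type D we require $p<q$. The \newword{pivot} is the lexicographically greatest cell $(p,q)$. An arc is \newword{frozen} if it starts before $p$ and ends after $q$. By maximality of the pivot, the positions $j>p$ with $z(j)>p$ form a trivial diagram, and every position $j$ with $q<j<z(p)$ belongs to a frozen arc.

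\begin{definition}\label{def:moves}
Attach a variable $X_i$ to each position $i$ of $z$, and let $(p,q)$ be the pivot. A \newword{move} from $z$ deletes the frozen arcs, makes one of the following replacements, and restores the frozen arcs in their old positions. We pad on the right with white dots to preserve the length, and count terms with multiplicity.
\begin{enumerate}
\item[(M1)] Suppose $p<q$. Let $v$ be obtained by exchanging the entries at $q$ and $z(p)$, so that $(p,q)$ is an arc of $v$. Move to $v$ with weight $X_pX_q-1$, or to any other term of $\Phi(v)$ with weight $X_pX_q$.
\item[(M2)] Suppose $p=q$ holds a left end, so the diagram is $u\sa\wh\cdots\wh$. Move to $u$ with weight $X_p^2-1$, to a term of $\Phi_\wh(u)$ with weight $X_p^2$, or to a term of $\Phi_\bl(u)$ with weight $X_p$.
\item[(M3)] Suppose $p=q$ holds a black dot, so the diagram is $u\bl\wh\cdots\wh$. Move to $u$, or to a term of $\Phi_\wh(u)$, with weight $X_p$.
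\end{enumerate}
The first option in (M1) and the first option in (M2) are \newword{idle}. Only (M1) occurs in type D.
\end{definition}

For Theorem~\ref{thm:main}, the positions are $1-n,\dots,2n$. They are divided into the \newword{store} $[1-n,0]$, the \newword{window} $[1,n]$, and the \newword{tail} $[n+1,2n]$. A \newword{store arc} is an arc with exactly one end in the store. The store is \newword{standard} if it consists of a block of black dots (type C) or short arcs (type D), followed by the left ends of store arcs, no two of which are nested.

\begin{definition}
For $\ell(\mu)\le\ell(\nu)$, the diagram $z(\mu,\nu)$ has a standard store, store arcs ending at the elements of $[n]\setminus\nu$, and an arc $(\nu_i,n+\mu_i)$ for each $i\le\ell(\mu)$. The remaining positions of the window and tail form a trivial diagram.

An arc $(i,n+j)$ with $1\le j\le n$ is \newword{forbidden} if $i<j$. A \newword{path} is a sequence of moves whose pivots $(p,q)$ have $p\ge1$ and whose diagrams have no forbidden arc. Its weight $\wt(\pi)$ is the product of the weights of its moves, evaluated at
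\[
X_j=T_j,\qquad X_{n+j}=T_j^{-1}\qquad(1\le j\le n).
\]
\end{definition}

\begin{example}\label{ex:small}
Take type C with $n=2$ and $\mu=\nu=(2)$. We draw an arc as a repeated letter and separate the three regions by bars. The diagrams that occur are
\begin{gather*}
z_1=\bl a|ab|\wh b,\qquad z_2=\bl a|ab|b\wh,\qquad z_3=\bl a|ba|b\wh,\qquad z_4=\bl a|\bl a|\wh\wh,\\
y_2=\bl a|a\wh|\wh\wh,\qquad y_1=\bl a|\wh a|\wh\wh,\qquad y_0=ba|ba|\wh\wh.
\end{gather*}
Here $z_1=z(\mu,\nu)$, while $y_2,y_1,y_0$ are $z(\emptyset,\lambda)$ for $\lambda=(2),(1),\emptyset$. Listing the permitted moves with their weights gives
\begin{align*}
z_1&\to(T_2/T_1-1)\,z_2+(T_2/T_1)\,z_3, & z_3&\to(T_1^2-1)\,y_1+T_1\,y_0,\\
z_2&\to(T_2^2-1)\,y_2+T_2^2\,y_1+T_2\,z_4, & z_4&\to T_1\,y_1.
\end{align*}
There are three paths to $y_1$, so
\[
K_{(1),(2)}^{(2)}=T_1T_2(T_2/T_1-1)+T_1^2(T_2/T_1-1)+(T_1^2-1)=T_2^2-1.
\]
Since $z_2=z((1),(2))$, we also read off $K_{(1),(1)}^{(2)}=T_1T_2+T_1^2$.
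\end{example}

\subsection{Organization}
Section~\ref{sec:background} collects the facts we use about divided differences and Schubert classes. Section~\ref{sec:polynomials} attaches a polynomial to each diagram, and Section~\ref{sec:transition} shows that the moves from a diagram expand its polynomial. Section~\ref{sec:paths} proves that paths terminate and have positive weights. In Section~\ref{sec:product}, we relate the polynomials to $K_T(\cX)$ and prove Theorem~\ref{thm:main}. Section~\ref{sec:application} derives Corollary~\ref{cor:main} and gives a further example.

\section{Background}\label{sec:background}

\subsection{Divided differences}
Let $s_i$ exchange $X_i$ and $X_{i+1}$. On Laurent polynomials, define
\[
\partial_if=\frac{X_{i+1}f-X_i\,s_if}{X_i-X_{i+1}},\qquad \theta_i=1+\partial_i,\qquad \partial_{[k]}=\partial_k\cdots\partial_2\partial_1 .
\]
The $\partial_i$ satisfy the braid relations. Each commutes with multiplication by $s_i$-invariants and has $s_i$-invariant image. Moreover, $\theta_if=0$ if and only if $s_if=f$. For $j\ne i,i+1$, we have
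\[
\partial_i(1)=-1,\qquad \partial_i(X_i)=0,\qquad \partial_i(X_i^2)=X_iX_{i+1},\qquad \partial_i(X_iX_j-1)=1.
\]
The braid relations and the identity $\partial_i(X_if)=X_{i+1}\theta_if$ give
\begin{align}
\partial_j\partial_{[k]}&=\partial_{[k]}\partial_{j+1}\qquad(1\le j<k),\label{eq:shift}\\
\partial_{[k]}(X_1f)&=X_{k+1}\,\theta_k\cdots\theta_1f.\label{eq:wire}
\end{align}
If $f$ is symmetric in $X_{\ell+1},\dots,X_N$, then the usual symmetrization formula reads
\begin{equation}\label{eq:sym}
\cS_\ell f:=\partial_{[N-\ell]}\cdots\partial_{[N-1]}f=\frac1{(N-\ell)!}\sum_{w\in S_N}w\left(\frac{f}{\prod_{i\le\ell}\prod_{i<j\le N}(X_i/X_j-1)}\right).
\end{equation}
In particular,
\begin{equation}\label{eq:kill}
\cS_\ell(X_if)=0\qquad\text{if $i<\ell$ and $s_if=f$}.
\end{equation}

\subsection{Schubert classes}
For positive integers $a=(a_1,\dots,a_\ell)$ with $\ell\le N$, put
\[
\Delta_a=\prod_{i=1}^{\ell}\Bigl(\prod_{j}(X_iX_j-1)\prod_{k<a_i}(X_iB_k-1)\Bigr),
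\]
where $i\le j\le N$ in type C and $i<j\le N$ in type D. Let $g_\lambda(X_1,\dots,X_N;B)=\cS_{\ell(\lambda)}\Delta_\lambda$, and let $g_\lambda=0$ if $\ell(\lambda)>N$. In type D we take $N$ even. With $x_i=X_i-1$ and $b_k=B_k-1$, these are the functions $GQ_\lambda(x|b)$ and $GP_\lambda(x|b)$ of \cite[Definition~2.1]{IN} at $\beta=1$. (A zero part in type D is harmless by \cite[Lemma~2.2]{IN}.) By \eqref{eq:sym}, $g_\lambda$ has the \newword{cancellation property}: it is unchanged on deleting two variables with values $U$ and $U^{-1}$ or, in type C, one variable with value $1$.

The torus-fixed points of $\cX$ are indexed by $\Lambda$, and a class in $K_T(\cX)$ is determined by its restrictions to them.

\begin{theorem}[Ikeda--Naruse {\cite[Theorem~1.1 and \S8]{IN}}]\label{thm:IN}
For $\lambda,\rho\in\Lambda$,
\[
\cO^\lambda|_\rho=(-1)^{|\lambda|}\,g_\lambda\bigl((T_i)_{i\in\rho};\,T_1^{-1},T_2^{-1},\dots\bigr).
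\]
\end{theorem}

Put $\nu^\vee=[n]\setminus\nu$, and let $\cO_\nu$ be the class of the opposite Schubert variety, of dimension $|\nu|$. It is the translate of $\cO^{\nu^\vee}$ by the longest Weyl group element, which acts on weights by $-1$ and on fixed points by $\rho\mapsto\rho^\vee$. Hence
\begin{equation}\label{eq:opposite}
\cO_\nu|_\rho=(-1)^{|\nu^\vee|}\,g_{\nu^\vee}\bigl((T_i^{-1})_{i\notin\rho};\,T_1,T_2,\dots\bigr).
\end{equation}
The equivariant Euler characteristic $\chi(\cO^\lambda\cdot\cO_\nu)$ is $1$ if $\lambda\le\nu$ and $0$ otherwise, since the product is the class of a Richardson variety; see \cite{Brion}. Let
\[
\xi_\nu=\sum_\eta(-1)^{|\nu|-|\eta|}\cO_\eta,
\]
where $\eta$ ranges over the shapes obtained by deleting a set of removable corners from $\nu$. By inclusion--exclusion, $\chi(\cO^\lambda\cdot\xi_\nu)=\delta_{\lambda,\nu}$. Therefore
\begin{equation}\label{eq:dual}
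\chi(\cO^\lambda\cdot\cO^\mu\cdot\xi_\nu)=(-1)^{|\nu|-|\lambda|-|\mu|}K_{\lambda,\mu}^\nu .
\end{equation}

\section{The polynomial of a diagram}\label{sec:polynomials}

In this section and the next, positions are numbered from $1$. Write $f^+=f(X_2,X_3,\dots)$. Put $E_k=\prod_{j=1}^k(X_1X_j-1)$ in type C and $E_k=\prod_{j=2}^k(X_1X_j-1)$ in type D.

\begin{definition}\label{def:G}
The empty diagram has polynomial $1$. For $z$ of length $L\ge1$, let
\[
G_z=\begin{cases}
G_u,&\text{if $z=u\wh$};\\
X_1\cdots X_L\,G_{\bar u},&\text{if $z=u\bl$};\\
\partial_{[p-1]}(E_{L-1}G_u^+),&\text{if $(p,L)$ is an arc and deleting it leaves $u$.}
\end{cases}
\]
We extend $G$ linearly to formal sums, writing $G(\,\cdot\,)$.
\end{definition}

Note that $G_z$ involves $X_L$ only when $z$ ends in a black dot.

\begin{proposition}\label{prop:local}
For $1\le i<L$, we have $\theta_iG_z=G(\theta_iz)$. In type D, we also have $G_{u\sa}=G_u$.
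\end{proposition}

In particular, a swap at $i$ changes $G_z$ to $\partial_iG_z$. Before the proof, we compute the effect of appending a short arc to a row of dots. When $u$ has length $m$, we abbreviate
\[
P=X_1\cdots X_m,\qquad Y=X_{m+1},\qquad Y'=X_{m+2},\qquad F_u=G_{u\sa}=\partial_{[m]}(E_{m+1}G_u^+).
\]

\begin{lemma}\label{lem:dots}
In type C, if $u$ consists of $m$ dots, then
\begin{equation}\label{eq:quadratic}
F_u=Y^2PG_{\bar u}+Yb_u-G_u\qquad\text{for some $b_u\in\Z[X_1,\dots,X_m]$.}
\end{equation}
\end{lemma}
\begin{proof}
We first claim that if $u$ does not end in $\bl$ and $f$ is symmetric in $X_2,\dots,X_{m+1}$, then
\begin{equation}\label{eq:pull}
\partial_{[m]}(fG_u^+)=G_u\,\partial_{[m]}f.
\end{equation}
This is clear for $m=0$. Let $u=v\wh$, so that $G_u=G_v$. If $v$ does not end in $\bl$, apply induction and then $\partial_m$. Otherwise $G_v=X_1\cdots X_{m-1}G_{\bar v}$. Put $h=f/X_1$. By induction applied to $\bar v$,
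\[
\partial_{[m]}(fG_v^+)=\partial_m\bigl(X_1\cdots X_m\,G_{\bar v}\,\partial_{[m-1]}h\bigr)=G_v\,X_{m+1}\,\theta_m\partial_{[m-1]}h.
\]
For $1\le j<m$, symmetry gives $\theta_{j+1}\partial_{[j-1]}h=0$, so $\theta_{j+1}\theta_j\partial_{[j-1]}h=\theta_{j+1}\partial_{[j]}h$. Thus $\theta_m\partial_{[m-1]}h=\theta_m\cdots\theta_1h$, and \eqref{eq:wire} yields \eqref{eq:pull}.

Let $R(x)=\prod_{j\le m+1}(xX_j-1)/(x/X_j-1)$. By \eqref{eq:sym}, $\partial_{[m]}(X_1^{-r}E_{m+1})$ is the sum of the residues of $x^{-r-1}R(x)$ at $X_1,\dots,X_{m+1}$. Computing instead the residues at $0$ and $\infty$, we find
\[
\partial_{[m]}E_{m+1}=P^2Y^2-1,\qquad \partial_{[m]}(E_{m+1}/X_1)=\sum_{j\le m+1}(X_j-X_j^{-1}).
\]
If $u$ does not end in $\bl$, then $G_{\bar u}=PG_u$, and \eqref{eq:pull} gives $F_u=G_u(P^2Y^2-1)$. If $u$ ends in $\bl$, then $G_u=PG_{\bar u}$, and \eqref{eq:pull} for $\bar u$ gives $F_u=G_uY\sum_{j\le m+1}(X_j-X_j^{-1})$. Both expressions have the form \eqref{eq:quadratic}.
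\end{proof}

For any $u$ in type C, \eqref{eq:quadratic} is equivalent to
\begin{equation}\label{eq:short}
\partial_{m+1}F_u=G_u+PYY'G_{\bar u}=G_{u\wh\wh}+G_{u\bl\bl}.
\end{equation}
Indeed, $F_u$ does not involve $Y'$, the operator $\partial_{m+1}$ kills $Y$, and it sends the other powers of $Y$ to polynomials of distinct degrees.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We induct on $L$.

\medskip\noindent
{\sf Case 1 ($i\le L-2$):}
If $z$ ends in a dot, use induction and the invariance of the rule for $\theta_i$ under reversing colors. Suppose $(p,L)$ is an arc. For $i=p$, the claim is the definition of $G$. For $i=p-1$, it holds because $G_z$ is in the image of $\partial_{p-1}$. For other $i$, commute $\partial_i$ past $\partial_{[p-1]}$, using \eqref{eq:shift} if $i<p-1$. The resulting operator commutes with $E_{L-1}$, and induction applies to $G_u^+$.

\medskip\noindent
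{\sf Case 2 ($i=L-1$, and $z$ does not end in a short arc):}
If the last two entries are dots, the definition shows that $G_z$ is $s_i$-invariant when their colors agree. It is $X_i$ times an $s_i$-invariant when they differ. This is as required.

Suppose the last two entries are a dot and then a right end. The factors of $E_{L-1}G_u^+$ involving $X_i$ are $X_1X_i-1$ for a white dot and $(X_1X_i-1)X_i$ for a black dot. The operator $\partial_i$ sends these to $1$ and $X_1X_iX_{i+1}$, respectively. In both cases we obtain the polynomial of the swapped diagram. That polynomial is therefore $s_i$-invariant, which settles the case of a right end followed by a dot.

Finally, let $z$ have nested arcs $(p,L)$ and $(p',L-1)$ with $p<p'$, and let $z'$ be the swapped diagram. Deleting both arcs leaves a diagram $v$. The polynomial $H=E_{L-2}E_{L-3}^+G_v^{++}$ is symmetric in $X_1,X_2$. With $H'=(X_1X_{L-1}-1)H$, the definition and \eqref{eq:shift} give
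\[
G_z=\partial_{[p-1]}\,\partial_{p'-1}\cdots\partial_2H',\qquad
G_{z'}=\partial_{[p'-1]}\,\partial_p\cdots\partial_2H'=\partial_{[p-1]}\,\partial_{p'-1}\cdots\partial_2\,\partial_1H'.
\]
Since $\partial_1H'=H=\partial_{L-1}H'$, we get $\partial_{L-1}G_z=G_{z'}$. Hence also $\theta_{L-1}G_{z'}=0$.

\medskip\noindent
{\sf Case 3 ($z=u\sa$ and $i=m+1$, where $m=L-2$):}
We must prove \eqref{eq:short} in type C and $F_u=G_u$ in type D. If $u$ has no arcs, use Lemma~\ref{lem:dots} in type C and $E_1=1$ in type D. Otherwise, consider the arc of $u$ that ends last, and let $v$ be the rest of $u$. Then $u$ is obtained from $\langle v\rangle$ by swaps at positions less than $m$. By Case~1, we may assume $u=\langle v\rangle$.

Let $y=\langle v\sa\rangle$. Swaps at $m+1$ and then $m$ take $y$ to $u\sa$, so $F_u=\partial_m\partial_{m+1}G_y$ by Cases~1 and~2. In type C, the braid relation and the same cases give
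\[
\partial_{m+1}F_u=\partial_m\partial_{m+1}\partial_mG_y=\partial_m\partial_{m+1}\bigl(G_{\langle v\wh\wh\rangle}+G_{\langle v\bl\bl\rangle}\bigr)=G_{u\wh\wh}+G_{u\bl\bl}.
\]
In type D, induction gives $G_y=E_{m+1}G_v^+$, so $F_u=E_{m-1}G_v^+=G_u$.
\end{proof}

Thus \eqref{eq:quadratic} holds for every $u$ in type C, and trivial diagrams have polynomial $1$ in both types. We also need to understand an arc that starts in the first position.

\begin{lemma}\label{lem:first}
Let $(1,b)$ be an arc of $z$, and let $u$ be obtained by deleting it. Then $G_z=E_{b-1}h$ for a polynomial $h$ such that:
\begin{enumerate}
\item at $X_b=X_1^{-1}$, we have $h=G_u(X_2,\dots,X_{b-1},X_{b+1},\dots)$;
\item if $G_u$ involves only its first $b-2$ variables, then $h=G_u^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $u$, write $h=h_b$, and use downward induction on $b$. For $b=L$, this is the definition. Moving the right end from $b+1$ to $b$ is a swap, so
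\[
h_b=\partial_b\bigl((X_1X_b-1)h_{b+1}\bigr).
\]
At $X_b=X_1^{-1}$, the right side equals $s_bh_{b+1}$, which proves (1). In the situation of (2), $h_{b+1}=G_u^+$ does not involve $X_b$ or $X_{b+1}$, so $h_b=h_{b+1}$.
\end{proof}

\section{The moves give a transition formula}\label{sec:transition}

The key point in type C is that the coefficients in \eqref{eq:quadratic} are themselves computed by a sweep.

\begin{lemma}\label{lem:coefficients}
In type C, for every diagram $u$,
\[
PG_{\bar u}=G_u+G(\Phi_\wh(u))\qquad\text{and}\qquad b_u=G(\Phi_\bl(u)).
\]
\end{lemma}
\begin{proof}
We compute the coefficient of $Y'^2$ in $F_{u\wh}$ and in $F_{u\bl}$, and compare with \eqref{eq:quadratic}. Note that reversing colors takes $\Phi_\bl(u)$ to $\Phi_\wh(\bar u)$.

By \eqref{eq:wire} and Proposition~\ref{prop:local},
\[
F_{u\wh}=\partial_{m+1}\partial_{[m]}\bigl((X_1Y'-1)G_{\langle u\rangle}\bigr)=YY'\,\partial_{m+1}G(\Phi(u\sa))-\partial_{m+1}F_u .
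\]
The last term is linear in $Y'$. For a term $y$ of $\Phi(u\sa)$, the polynomial $\partial_{m+1}G_y$ involves $Y'$ in only two cases. If $y=u\sa$, it is $G_u+PYY'G_{\bar u}$. If $y$ has a black dot in position $m+1$, it is $G_{w\bl}=PYY'G_{\bar w}$, where $w$ is the corresponding term of $\Phi_\bl(u)$. So the coefficient of $Y'^2$ in $F_{u\wh}$ is $PY^2(G_{\bar u}+G(\Phi_\wh(\bar u)))$. By \eqref{eq:quadratic}, it also equals $PYG_{\bar u\bl}=P^2Y^2G_u$. This proves the first identity, with $\bar u$ in place of $u$.

Next, the definition of $G$ and the first identity give
\begin{equation}\label{eq:black}
F_{u\bl}=PYY'\,\partial_{m+1}(Y'F_{\bar u})-\partial_{m+1}\Bigl(Y'F_u+Y'\sum_{w}J_w\Bigr),\qquad J_w=\partial_{[m]}(E_{m+1}G_w^+),
\end{equation}
where $w$ ranges over the terms of $\Phi_\wh(u)$. Each $w$ has an arc $(a,m+1)$; let $v$ be the rest of $w$. The polynomial $H=E_{m+1}E_m^+G_v^{++}$ is symmetric in $X_1,X_2$. Hence, by \eqref{eq:shift},
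\[
J_w=\partial_{[m]}\partial_a\cdots\partial_2H=\partial_{[a-1]}\partial_{[m]}H=-\partial_{[a-1]}(E_{m+1}F_v^+).
\]
Applying \eqref{eq:quadratic} to $v$ shows that $J_w$ has degree at most $3$ in $Y$, and that its coefficient of $Y^3$ is $-P\,\partial_{[a-1]}(E_mG_{\bar v}^+)=-PG_{\bar w}$.

For $k=0,1,2,3$, the polynomial $\partial_{m+1}(Y'Y^k)$ equals $-Y-Y'$, $-YY'$, $0$, and $(YY')^2$, respectively. So the coefficient of $Y'^2$ in \eqref{eq:black} is
\[
PYG_{\bar u}-PY^2b_{\bar u}+PY^2G(\Phi_\bl(\bar u)).
\]
By \eqref{eq:quadratic}, it also equals $PYG_{\bar u\wh}=PYG_{\bar u}$. This proves the second identity.
\end{proof}

\begin{proposition}\label{prop:transition}
If $z$ has a cell, then $G_z=\sum\wt(z\to y)\,G_y$, summed over all moves $z\to y$.
\end{proposition}
\begin{proof}
Suppose first that there are no frozen arcs. For (M2) and (M3), Lemma~\ref{lem:coefficients} gives the required identities
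\begin{align*}
G_{u\sa}&=(Y^2-1)G_u+Y^2G(\Phi_\wh(u))+YG(\Phi_\bl(u)),\\
G_{u\bl}&=YG_u+YG(\Phi_\wh(u)).
\end{align*}

For (M1), we have $z(p)=q+1$. Deleting the arc at $p$ from either $z$ or $v$ leaves the same diagram $u$. In type C, $u$ has only white dots after its first $q-2$ positions. In type D, $u$ is a diagram of length $q-2$ or $q-1$ followed by short arcs. In both types, $G_u$ involves only its first $q-2$ variables. Let $z_0$ and $v_0$ be obtained from $z$ and $v$ by sliding the left end at $p$ to position $1$. Lemma~\ref{lem:first}(2) gives $G_{z_0}=(X_1X_q-1)G_{v_0}$. Swaps recover $z$ and $v$ from $z_0$ and $v_0$. So applying $\partial_{[p-1]}$ and using \eqref{eq:wire}, we get
\[
G_z=X_pX_q\,G(\Phi(v))-G_v,
\]
as required.

Now suppose there are $r$ frozen arcs, and start from the identity obtained after deleting them. Enclose each of its diagrams in $r$ nested arcs. This shifts the variables and multiplies every term by the same polynomial, so the identity persists. Move the new right ends leftward to their proper places, innermost first. Each passes only entries whose partners lie after its own left end, so every step is a swap in all the diagrams at once. Then move the new left ends rightward to their places, innermost first. Each passes only entries that lie before $p$ and have partners at most $q$, so again every step is a swap in all the diagrams. No step involves position $p$ or $q$. The corresponding operators $\partial_j$ therefore commute with the weights, and Proposition~\ref{prop:local} completes the proof.
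\end{proof}

\section{Paths terminate and have positive weights}\label{sec:paths}

We return to the positions $1-n,\dots,2n$. Call the arc being swept the \newword{main arc}, and call the entry in the left position of each $\theta_i$ the \newword{carrier}. A swap lets the carrier continue and returns the next entry to its original position. Any other option leaves an entry behind and produces a new carrier. Thus each term of a sweep has positions $j_1<\dots<j_s=p$ with the following property. The main left end lands at $j_1$, the entries originally at $j_1,\dots,j_{s-1}$ advance to $j_2,\dots,j_s$, and all other entries keep their places. The one exception is that both ends of an arc may be turned into dots along the way.

\begin{lemma}\label{lem:terminate}
Every move makes the pivot lexicographically smaller, or leaves no cell. A move with $p\ge1$ preserves standardness of the store. If $z$ has a standard store, no forbidden arc, and no cell with $p\ge1$, then $z=z(\emptyset,\lambda)$ for some $\lambda\in\Lambda$.
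\end{lemma}
\begin{proof}
After a move $z\to y$, the positions $j>p$ with $y(j)>p$ still form a trivial diagram, and $y(p)\le q$. In (M2) and (M3), position $p$ of $y$ holds a white dot or a right end. This gives the first claim.

In a standard store, the frozen left ends come last, and $\theta_i$ vanishes on any two consecutive entries. So the main left end either passes through the store, leaving it unchanged, or lands on its last unfrozen position. In the second case, the main arc ends after every other unfrozen store arc and before every frozen one. This includes the store arc created in type D when the right end of a short arc is carried out of the store. Finally, the right ends of two non-nested arcs are never swapped. So the store remains standard.

For the last claim, the positions $j\ge1$ with $z(j)\ge1$ form a trivial diagram, and every store arc ends in the window. Let $\lambda$ consist of the other window positions. In type D the number of store arcs is even, so $\lambda\in\Lambda$.
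\end{proof}

All cells of $z(\mu,\nu)$ have $p\le n$. Hence every pivot along a path from $z(\mu,\nu)$ has $1\le p\le n$.

\begin{lemma}\label{lem:positive}
If $\pi$ is a path from $z(\mu,\nu)$ to $z(\emptyset,\lambda)$, then $\wt(\pi)T^\lambda/T^\nu$ has the form stated in Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
An idle move with $q\le n$ has weight $T_pT_q-1$. If $q=n+j$, its weight is $T_p/T_j-1$, and $j<z(p)-n\le p$ because the arc at $p$ is not forbidden. In both cases the weight is $e^{-\alpha}-1$ for a positive root $\alpha$.

For monomials, write $M\succeq M'$ if $M/M'$ is a product of characters $e^{-\alpha}$ with $\alpha$ a positive root and, in type C, of the $T_i$. Let $m(z)$ be the product of $T_j$ over the right ends $j$ of store arcs. Idle moves preserve $m(z)$, and $T^\lambda/T^\nu=m(z(\mu,\nu))/m(z(\emptyset,\lambda))$. We claim that each other move $z\to y$ of $\pi$, with weight $W$, satisfies
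\[
Q:=W\,m(z)/m(y)\succeq1.
\]

Consider (M2) and (M3). If a carrier is a right end, then so is every later carrier. In the terms of $\Phi_\wh$ and $\Phi_\bl$, the last carrier is a dot, so no right end advances. The only possible new store arc ends at $p$. Hence $m(y)/m(z)\preceq T_p\preceq W$.

Consider (M1), and let $j$ be the least of $j_1,\dots,j_s$ in the window. By telescoping, the right ends that advance within the window multiply $m$ by a factor $\preceq T_p/T_j$. If $j=j_1$, no store arc is created or destroyed, so $Q\succeq T_jX_q$. Now $T_jX_q\succeq1$: either $j<q\le n$, or $q=n+k$ with $k\le j$ because the arc $(j,q)$ is not forbidden. If instead $j_1\le0$, then $q\le n$ and the main arc becomes a store arc, contributing $T_q$. One entry leaves the store, and there are three possibilities.
\begin{itemize}
\item It is a black dot. Then we are in type C and $Q\succeq T_j\succeq1$.
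\item It is the left end of an arc ending at $c$. That arc ceases to be a store arc, so $Q\succeq T_cT_j\succeq1$. (In type D we have $c\ne j$, since $\theta_i$ vanishes on a short arc.)
\item It is the right end of a short arc, in type D. It lands at $j$ and contributes $T_j$, so $Q\succeq1$.
\end{itemize}

Multiplying along $\pi$ shows that the monomial part of $\wt(\pi)T^\lambda/T^\nu$ is $\succeq1$. This finishes type D. In type C, the number of black dots goes from $\ell(\nu)$ to $\ell(\lambda)$, and its parity changes exactly at the moves of weight $T_p$. So the monomial part has even total degree. It is therefore a product of $T_1^2$ and the ratios $T_{i+1}/T_i$.
\end{proof}

\section{Diagrams represent products of Schubert classes}\label{sec:product}

\subsection{Grassmannian diagrams}
In the next lemma, positions are numbered from $1$.

\begin{lemma}\label{lem:grass}
Suppose $z$ begins with a trivial diagram of length $N-\ell$, followed by the left ends of non-nested arcs ending at $N+a_\ell<\dots<N+a_1$, where $a_\ell\ge1$. Suppose the remaining positions form a trivial diagram. With $B_k=X_{N+k}$, we have $G_z=\cS_\ell\Delta_a$. In type C, if the initial $N-\ell$ dots are made black, then $G_z=\cS_\ell(\Delta_aX_{\ell+1}\cdots X_N)$.
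\end{lemma}
\begin{proof}
Move the left ends to the front, so that $(i,N+a_i)$ is an arc for each $i\le\ell$. By Lemma~\ref{lem:first}(2) and induction on $\ell$, this diagram has polynomial $\Delta_a$, or $\Delta_aX_{\ell+1}\cdots X_N$ in the black case. We recover $z$ by the swaps encoded in $\partial_{[N-\ell]}\cdots\partial_{[N-1]}$.
\end{proof}

Let $\epsilon$ index the shape with one box, so $\epsilon=\{1\}$ in type C and $\epsilon=\{2,1\}$ in type D. Then
\begin{equation}\label{eq:box}
1+g_\epsilon=(X_1\cdots X_N)^2\quad\text{in type C},\qquad 1+g_\epsilon=X_1\cdots X_N\quad\text{in type D}.
\end{equation}
The first formula was computed in Lemma~\ref{lem:dots}. For the second, Lemma~\ref{lem:grass} and the move (M1) give $g_\epsilon=(X_{N-1}X_N-1)+X_{N-1}X_N\,g_\epsilon(X_1,\dots,X_{N-2})$.

\subsection{Restriction to fixed points}
If $z$ has a standard store, then $G_z$ is symmetric in the store variables by Proposition~\ref{prop:local}. For $\rho\in\Lambda$, define a specialization $\Psi_\rho$ of such polynomials as follows.
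\begin{itemize}
\item The window variables are $X_j=T_j$. The tail variables $X_{n+j}=B_j$ stay free.
\item The store variables take the values $T_i^{-1}$ for $i\notin\rho$. The other $\ell(\rho)$ store variables take the values $U_1,U_1^{-1},U_2,U_2^{-1},\dots$, where the $U_k$ are new indeterminates. If $\ell(\rho)$ is odd, which happens only in type C, one of them takes the value $1$.
\end{itemize}
The $2n$ values in the store and window are distinct. Each store value has its inverse in the store or window, and in type D that inverse is at a different position.

\begin{lemma}\label{lem:forbidden}
If $z$ has a standard store and a forbidden arc, then $\Psi_\rho(G_z)$ vanishes when $B_j=T_j^{-1}$ for all $j$.
\end{lemma}
\begin{proof}
Among the arcs starting weakly before a given forbidden arc, take the one ending last. It is a forbidden arc $(i,n+j)$. Slide its left end to the first position, obtaining $z_0$. Then $z$ is recovered from $z_0$ by swaps among positions at most $i$. So $G_z$ is a combination of copies of $G_{z_0}$ with the variables in those positions permuted. The denominators of the coefficients do not vanish under $\Psi_\rho$. By Lemma~\ref{lem:first}, each copy is divisible by $\prod_{k<n+j}(X_aX_k-1)$ for some $a\le i$, where $k=a$ is omitted in type D. If $a$ is in the store, one of these factors vanishes. Otherwise $1\le a<j$, and the factor with $k=n+a$ vanishes.
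\end{proof}

\begin{lemma}\label{lem:ideal}
Let $\Pi$ be the product of the store variables. For $\nu,\rho\in\Lambda$,
\[
T^{\nu^\vee}\,\Psi_\rho(\Pi\,G_{z(\emptyset,\nu)})=(-1)^{|\nu^\vee|}\,\xi_\nu|_\rho .
\]
\end{lemma}
\begin{proof}
Put $\kappa=\nu^\vee$ and $\ell=\ell(\kappa)$. In this proof, call the store variables $X_1,\dots,X_n$ and form $\Delta_a$ with $B_k=T_k$. By Lemma~\ref{lem:grass} and \eqref{eq:box},
\[
T^\kappa\,\Pi\,G_{z(\emptyset,\nu)}=\cS_\ell\Bigl(\Delta_\kappa\cdot\prod_{i\le\ell}X_iT_{\kappa_i}\cdot\bigl(1+g_\epsilon(X_{\ell+1},\dots,X_n)\bigr)\Bigr).
\]
By \eqref{eq:sym}, the last factor either leaves the sequence $\kappa$ alone or appends $\epsilon$ to it. Next, for $i=\ell,\dots,1$ in turn, expand $X_iT_{\kappa_i}=1+(X_iT_{\kappa_i}-1)$. This either leaves the $i$th entry alone or increases it by $1$.

If some step makes the $(i+1)$st entry equal to $\kappa_i$, then the current $\Delta_a$ is symmetric in $X_i,X_{i+1}$ while the factor $X_i$ is still present. That term vanishes by \eqref{eq:kill}. In type D, the term appending $(2,1)$ after $\kappa_\ell=1$ vanishes for the same reason, since \eqref{eq:kill} lets us replace $\Delta_{(2,1)}$ by $-\Delta_{(1,1)}$. What remains is $\sum g_{\kappa'}$, summed over the shapes $\kappa'$ obtained by adding a set of addable corners to $\kappa$.

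By cancellation, $\Psi_\rho$ sends $g_{\kappa'}$ to $g_{\kappa'}((T_i^{-1})_{i\notin\rho};T_1,T_2,\dots)$. This is zero if $\kappa'_1=n+1$, because each term has a factor $\prod_{k\le n}(T_k/T_i-1)$. Otherwise it is given by \eqref{eq:opposite}. Complementation reverses the order on $\Lambda$, so the sum is $(-1)^{|\kappa|}\xi_\nu|_\rho$.
\end{proof}

\begin{lemma}\label{lem:product}
For $\mu,\nu,\rho\in\Lambda$ with $\ell(\mu)\le\ell(\nu)$,
\[
\Psi_\rho(G_{z(\mu,\nu)})=g_\mu\bigl((T_i)_{i\in\rho};B\bigr)\cdot\Psi_\rho(G_{z(\emptyset,\nu)}).
\]
\end{lemma}
\begin{proof}
Keeping $\mu$ and the tail fixed, we let the store and window have any common size $s$ and induct on $s$. Thus $\nu,\rho\subseteq[s]$, with even cardinalities in type D. Write $f\equiv f'$ if $\Psi_\rho(f-f')=0$ for all such $\rho$. For $1\le i<s$, we have $\Psi_\rho(s_if)=s_i\Psi_{s_i\rho}(f)$, so $\partial_i$ preserves $\equiv$. By cancellation, our claim is that
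\begin{equation}\label{eq:claim}
G_{z(\mu,\nu)}\equiv g_\mu(X_{1-s},\dots,X_s;B)\,G_{z(\emptyset,\nu)}.
\end{equation}
If $i\in\nu$ and $i+1\in[s]\setminus\nu$, then a swap at $i$ takes $z(\mu,\nu)$ to $z(\mu,s_i\nu)$, and likewise for $z(\emptyset,\nu)$. Since $g_\mu$ is symmetric, it suffices to prove \eqref{eq:claim} for $\nu=[r]$.

\medskip\noindent
{\sf Case 1 ($r<s$):}
Let $z$ be $z(\mu,\nu)$ or $z(\emptyset,\nu)$. It has the arc $(0,s)$. Deleting this arc gives the corresponding diagram $u$ of size $s-1$. Slide the left end of the arc to the first position, obtaining $z_0$. The polynomial $G_{z_0}$ is symmetric in the other store variables. So \eqref{eq:sym} with $\ell=1$ writes $G_z$ as a sum over the choice of store variable placed in the first position of $G_{z_0}$.

By Lemma~\ref{lem:first}, $\Psi_\rho$ kills every summand except the one where that variable has value $T_s^{-1}$. Hence $\Psi_\rho(G_z)=0$ if $s\in\rho$. If $s\notin\rho$, then Lemma~\ref{lem:first}(1) gives $\Psi_\rho(G_z)=c_\rho\Psi_\rho(G_u)$, where $c_\rho$ is the same for both choices of $z$. The claim follows by induction.

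\medskip\noindent
{\sf Case 2 ($r=s$):}
In type D, Lemma~\ref{lem:grass} with $N=2s$ gives $G_{z(\mu,\nu)}=g_\mu$, and $G_{z(\emptyset,\nu)}=1$. In type C, we have $G_{z(\emptyset,\nu)}=\Pi$. Put $k=\ell(\mu)$, and let $y$ be obtained from $z(\mu,\nu)$ by sliding its left ends to positions $1,\dots,k$. Let $y^\wh$ be $y$ with its store made white.

Expand $G_y$ and $G_{y^\wh}$ by Lemma~\ref{lem:grass} and \eqref{eq:sym}, with $N=s+k$. A summand in which a store variable occupies one of the first $k$ slots is killed by $\Psi_\rho$. Indeed, $\Delta_a$ contains a factor pairing that variable with every variable of the store and window. In each other summand, the last $s$ slots hold exactly the store variables. Hence $G_y\equiv\Pi\,G_{y^\wh}$. Now apply the swaps in the window that take $y$ to $z(\mu,\nu)$. They take $y^\wh$ to a diagram with polynomial $g_\mu$, by Lemma~\ref{lem:grass} with $N=2s$. This proves \eqref{eq:claim}.
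\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $\mu\le\nu$, the diagram $z(\mu,\nu)$ has no forbidden arc. Expand its polynomial by repeated use of Proposition~\ref{prop:transition}, stopping at any diagram that has a forbidden arc or has no cell with $p\ge1$. By Lemma~\ref{lem:terminate}, this process is finite, all stores are standard, and each final diagram without a forbidden arc is some $z(\emptyset,\eta)$.

Apply $\Psi_\rho$ and set $B_j=T_j^{-1}$. Lemma~\ref{lem:forbidden} removes the diagrams with forbidden arcs. Lemma~\ref{lem:product} and Theorem~\ref{thm:IN} then give
\[
(-1)^{|\mu|}\,\cO^\mu|_\rho\cdot\Psi_\rho(G_{z(\emptyset,\nu)})=\sum_{\eta\in\Lambda}\ \sum_{\pi}\wt(\pi)\,\Psi_\rho(G_{z(\emptyset,\eta)}),
\]
where $\pi$ ranges over paths from $z(\mu,\nu)$ to $z(\emptyset,\eta)$. Multiply by $T^{\nu^\vee}\Psi_\rho(\Pi)$ and use Lemma~\ref{lem:ideal}. As $\rho$ is arbitrary, we obtain in $K_T(\cX)$ that
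\[
\cO^\mu\cdot\xi_\nu=\sum_{\eta\in\Lambda}(-1)^{|\nu|-|\eta|-|\mu|}\Bigl(\sum_\pi\frac{T^\eta}{T^\nu}\wt(\pi)\Bigr)\xi_\eta .
\]
Multiplying by $\cO^\lambda$ and applying $\chi$ gives the formula of the theorem, by \eqref{eq:dual}. The statement about the summands is Lemma~\ref{lem:positive}.\qed

\section{Application of Theorem~\ref{thm:main}}\label{sec:application}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Ordinary $K$-theory is obtained by setting every $T_i=1$. A path then contributes $0$ if it has an idle move and $1$ otherwise, which proves (1).

Put $d=|\lambda|+|\mu|-|\nu|$, and expand $(-1)^dK_{\lambda,\mu}^\nu$ as a power series in the $t_i$. By the equivariant Chern character, it has no terms of degree below $d$, and its part of degree $d$ is the structure constant in $H_T^\star(\cX)$. A path with $k$ idle moves contributes a series with lowest term $(-1)^{d+k}\prod\alpha$. For fixed $k$, these products of positive roots cannot cancel. Hence every path has $k\ge d$, and (2) follows. The final statement is the case $d=0$ in type D, together with \cite{Pragacz}.
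\end{proof}

\begin{example}
We compute in $K(\LG(3,6))$ with $\mu=(2)$ and $\nu=(3,1)$, in the notation of Example~\ref{ex:small}. There are four paths from $z(\mu,\nu)=\bl\bl a|\wh ab|\wh b\wh$ with no idle move. After the initial diagram, they are
\begin{align*}
\bl\bl a|ba\wh|b\wh\wh&\ \to\ \bl\bl b|aab|\wh\wh\wh\ \to\ \bl ab|a\wh b|\wh\wh\wh,\\
\bl\bl a|\wh ba|b\wh\wh&\ \to\ \bl\bl a|bba|\wh\wh\wh\ \to\ \bl ba|b\wh a|\wh\wh\wh,\\
\bl\bl a|\wh ba|b\wh\wh&\ \to\ \bl ba|\bl ba|\wh\wh\wh\ \to\ \bl ba|\wh ba|\wh\wh\wh,\\
\bl\bl a|b\wh a|b\wh\wh&\ \to\ \bl ba|\bl ba|\wh\wh\wh\ \to\ \bl ba|\wh ba|\wh\wh\wh.
\end{align*}
The first two end at $z(\emptyset,(2))$, and the last two end at $z(\emptyset,(1))$. So $\cO^{(3,1)}$ has coefficient $2$ in $\cO^{(2)}\cdot\cO^{(2)}$ and coefficient $-2$ in $\cO^{(1)}\cdot\cO^{(2)}$.
\end{example}

\begin{remark}
By Lemma~\ref{lem:terminate}, a path has at most $2n^2$ moves, and each move is specified by $O(n)$ local choices. Thus the objects counted in Corollary~\ref{cor:main}(1) have size polynomial in $n$ and can be recognized in polynomial time. We have not found a bijection between our paths and the constructed tableaux of \cite{EP}. We also leave open whether the particular tableau formulas conjectured in \cite{RYY,AHHP} hold.
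\end{remark}

\begin{thebibliography}{BCMP18}

\bibitem[AGM11]{AGM}
D.~Anderson, S.~Griffeth, and E.~Miller, \emph{Positivity and Kleiman transversality in equivariant $K$-theory of homogeneous spaces}, J. Eur. Math. Soc. \textbf{13} (2011), 57--84.

\bibitem[AHHP25]{AHHP}
J.~Arroyo, Z.~Hamaker, G.~Hawkes, and J.~Pan, \emph{Type C $K$-Stanley symmetric functions and Kra\'skiewicz--Hecke insertion}, arXiv:2503.16641.

\bibitem[Bri02]{Brion}
M.~Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J. Algebra \textbf{258} (2002), 137--159.

\bibitem[Buc02]{Buch}
A.~S. Buch, \emph{A Littlewood--Richardson rule for the $K$-theory of Grassmannians}, Acta Math. \textbf{189} (2002), 37--78.

\bibitem[BCMP18]{BCMP}
A.~S. Buch, P.-E. Chaput, L.~C. Mihalcea, and N.~Perrin, \emph{A Chevalley formula for the equivariant quantum $K$-theory of cominuscule varieties}, Algebr. Geom. \textbf{5} (2018), 568--595.

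\bibitem[BR12]{BR}
A.~S. Buch and V.~Ravikumar, \emph{Pieri rules for the $K$-theory of cominuscule Grassmannians}, J. Reine Angew. Math. \textbf{668} (2012), 109--132.

\bibitem[BS16]{BS}
A.~S. Buch and M.~J. Samuel, \emph{$K$-theory of minuscule varieties}, J. Reine Angew. Math. \textbf{719} (2016), 133--171.

\bibitem[CTY14]{CTY}
E.~Clifford, H.~Thomas, and A.~Yong, \emph{$K$-theoretic Schubert calculus for $\OG(n,2n+1)$ and jeu de taquin for shifted increasing tableaux}, J. Reine Angew. Math. \textbf{690} (2014), 51--63.

\bibitem[EP25]{EP}
S.~Estupi\~n\'an-Salamanca and O.~Pechenik, \emph{Constructed tableaux and a new shifted Littlewood--Richardson rule}, arXiv:2503.14609.

\bibitem[Gra01]{Graham}
W.~Graham, \emph{Positivity in equivariant Schubert calculus}, Duke Math. J. \textbf{109} (2001), 599--614.

\bibitem[HMP18]{HMP:transition}
Z.~Hamaker, E.~Marberg, and B.~Pawlowski, \emph{Transition formulas for involution Schubert polynomials}, Selecta Math. \textbf{24} (2018), 2991--3025.

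\bibitem[HMP19]{HMP:positivity}
Z.~Hamaker, E.~Marberg, and B.~Pawlowski, \emph{Schur $P$-positivity and involution Stanley symmetric functions}, Int. Math. Res. Not. (2019), 5389--5440.

\bibitem[IN13]{IN}
T.~Ikeda and H.~Naruse, \emph{$K$-theoretic analogues of factorial Schur $P$- and $Q$-functions}, Adv. Math. \textbf{243} (2013), 22--66.

\bibitem[KT03]{KT}
A.~Knutson and T.~Tao, \emph{Puzzles and (equivariant) cohomology of Grassmannians}, Duke Math. J. \textbf{119} (2003), 221--260.

\bibitem[Las01]{Lascoux}
A.~Lascoux, \emph{Transition on Grothendieck polynomials}, Physics and combinatorics, 2000 (Nagoya), World Scientific, 2001, 164--179.

\bibitem[LS85]{LS}
A.~Lascoux and M.-P. Sch\"utzenberger, \emph{Schubert polynomials and the Littlewood--Richardson rule}, Lett. Math. Phys. \textbf{10} (1985), 111--124.

\bibitem[LR14]{LiRavikumar}
C.~Li and V.~Ravikumar, \emph{Equivariant Pieri rules for isotropic Grassmannians}, arXiv:1406.4680.

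\bibitem[LV83]{LV}
G.~Lusztig and D.~A. Vogan, Jr., \emph{Singularities of closures of $K$-orbits on flag manifolds}, Invent. Math. \textbf{71} (1983), 365--379.

\bibitem[Mar25]{Marberg}
E.~Marberg, \emph{Classical double Grothendieck transitions}, arXiv:2512.19045.

\bibitem[MP19a]{MP:orbits}
E.~Marberg and B.~Pawlowski, \emph{$K$-theory formulas for orthogonal and symplectic orbit closures}, arXiv:1906.00907.

\bibitem[MP19b]{MP:symplectic}
E.~Marberg and B.~Pawlowski, \emph{On some properties of symplectic Grothendieck polynomials}, arXiv:1906.01286.

\bibitem[MS99]{MS}
A.~I. Molev and B.~E. Sagan, \emph{A Littlewood--Richardson rule for factorial Schur functions}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4429--4443.

\bibitem[PY17a]{PY:KT}
O.~Pechenik and A.~Yong, \emph{Equivariant $K$-theory of Grassmannians}, Forum Math. Pi \textbf{5} (2017), e3.

\bibitem[PY17b]{PY:genomic}
O.~Pechenik and A.~Yong, \emph{Genomic tableaux}, J. Algebraic Combin. \textbf{45} (2017), 649--685.

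\bibitem[Pra91]{Pragacz}
P.~Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, Topics in invariant theory, Lecture Notes in Math. 1478, Springer, 1991, 130--191.

\bibitem[Rob21]{Robichaux}
C.~Robichaux, \emph{Shifted edge labeled tableaux and localizations}, arXiv:2111.02971.

\bibitem[RYY22]{RYY}
C.~Robichaux, H.~Yadav, and A.~Yong, \emph{Equivariant cohomology, Schubert calculus, and edge labeled tableaux}, Facets of algebraic geometry, Vol.~II, Cambridge Univ. Press, 2022, 284--335.

\bibitem[Ste89]{Stembridge}
J.~R. Stembridge, \emph{Shifted tableaux and the projective representations of symmetric groups}, Adv. Math. \textbf{74} (1989), 87--134.

\bibitem[WY17]{WY}
B.~J. Wyser and A.~Yong, \emph{Polynomials for symmetric orbit closures in the flag variety}, Transform. Groups \textbf{22} (2017), 267--290.

\end{thebibliography}
\end{document}
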